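\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\eps}{\epsilon}
\newcommand{\ups}{\upsilon}
\newcommand{\od}[1]{\langle#1\rangle}
\newcommand{\ev}[1]{\langle\hspace{-2pt}\langle#1\rangle\hspace{-2pt}\rangle}
\newcommand{\wt}[1]{\|#1\|}
\newcommand{\ar}{\operatorname{ar}}
\newcommand{\Sa}{{\mathcal S}}
\newcommand{\Ka}{{\mathcal K}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\step}[1]{\medskip{\sl #1}\smallskip}

\begin{document}

\title[Ramsey numbers for many cycles]
{The Ramsey numbers \\ for many long cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ramsey number for $t$ even cycles of length about $n$ and
$s$ odd cycles of comparable lengths is $2^s(t-7/8+o(1))n$, where first $n$
and then $t$ tends to infinity. In particular, the conjectured value
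$(t-1+o(1))n$ of the $t$-color Ramsey number for paths and even cycles is
wrong for every large $t$.
\end{abstract}

\maketitle

\section{Introduction}

For graphs $G_1,\dots,G_k$, let $R(G_1,\dots,G_k)$ denote the least $N$ such
that, however the edges of $K_N$ are colored with $1,\dots,k$, some color $i$
contains a copy of $G_i$. We write $R_k(G)$ when all the graphs equal $G$.
Our subject is the case of long cycles and many colors.

Three colors are well understood. Following {\L}uczak~\cite{L}, Figaj and
{\L}uczak \cite{FL1,FL} found the asymptotic value of the Ramsey number for
any three cycles of comparable lengths and arbitrary parities. Exact results
were obtained later by Benevides and Skokan~\cite{BS} and Ferguson~\cite{Fer},
among others. For more colors, Jenssen and Skokan~\cite{JS} proved that
$R_k(C_n)=2^{k-1}(n-1)+1$ for all large odd $n$. Even cycles have turned out
to be harder. For $t\ge4$ and even $n$ the best bounds known so far are
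\begin{equation}\label{eq:old}
(t-1+o(1))n\le R_t(C_n)\le (t-\tfrac12+o(1))n ,
\end{equation}
and the same is true for the path $P_n$. The lower bound is due to Sun, Yang,
Xu and Li~\cite{SYXL}. The upper bound was proved by Knierim and Su~\cite{KS},
who improved on results of {\L}uczak, Simonovits and Skokan~\cite{LSS},
S\'ark\"ozy~\cite{Sar}, and Davies, Jenssen and Roberts~\cite{DJR}. The lower
bound is sharp for $t=3$, and it has been conjectured that
$R_t(P_n)=(t-1+o(1))n$ for all larger $t$ as well (see
\cite[Section~5]{CDF} and the discussion in~\cite{DJR}).

We prove a many-color counterpart of the theorem of Figaj and {\L}uczak. It
improves both sides of~\eqref{eq:old} for large $t$, and the two new bounds
meet in the limit. As in~\cite{FL}, by $\ev x$ and $\od x$ we mean $x$ rounded
down to an even and to an odd integer, respectively.

\begin{thm}\label{thm:main}
For integers $t\ge1$, $s\ge0$ and reals $0<\beta_1,\dots,\beta_s\le\sqrt t$, put
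$$R(n)=R(\underbrace{C_{\ev n},\dots,C_{\ev n}}_{t},
C_{\od{\beta_1n}},\dots,C_{\od{\beta_sn}})\,.$$
\begin{enumerate}
\item[(i)] For every $\eps>0$ there is $t_0=t_0(\eps)$ such that, if
$t\ge t_0$, then
$$R(n)\ge 2^s\big(t-\tfrac78-\eps\big)n$$
for all large $n$. This remains true with $P_n$ in place of $C_{\ev n}$.
\item[(ii)] There is an absolute constant $K$ such that, as $n\to\infty$,
$$R(n)\le 2^s\big(t-\tfrac78+K/t+o(1)\big)n\,.$$
\end{enumerate}
\end{thm}

The case $s=0$ disproves the above conjecture for every large $t$, both for
paths and for even cycles, and shows that $7/8$ is the right constant. We do
not determine the asymptotic value of $R_t(C_{\ev n})$ for any individual
$t\ge4$, and we do not know the smallest $t$ for which the conjecture fails.
Note also that, unlike in~\cite{FL}, our even cycles have a common length.

The paper is organized as follows. In Section~\ref{sec:schemes} we reduce
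Theorem~\ref{thm:main} to a question about covering the pairs of a weighted
set. Section~\ref{sec:aux} collects three auxiliary results. In
Section~\ref{sec:gadget} we describe the small configuration from which the
constant $7/8$ comes. The lower and the upper bound are then proved in
Sections~\ref{sec:lower} and~\ref{sec:upper}.

A \emph{weighted set} is a finite set $V$ whose elements $u$ have positive
weights $\wt u$. For $X\subseteq V$ we denote by $|X|$ its cardinality and by
$\wt X$ its total weight, and we put $\int_Xf=\sum_{u\in X}\wt u f(u)$. For a
function $E$ of two variables, $E(X,X')$ stands for
$\sum_{u\in X}\sum_{v\in X'}\wt u\wt vE(u,v)$. Finally, $[m]=\{1,\dots,m\}$.

\section{Cycles and schemes}\label{sec:schemes}

A \emph{cell} in a weighted set $V$ is a subset $C$ together with a partition
$C=S_C\cup T_C\cup U_C$. We denote the weights of the three parts by
$\sigma_C,\tau_C,\ups_C$, and drop the index when there is no danger of
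confusion. The set $S_C$ is the \emph{center} of $C$, and $2\sigma+\ups$ is
its \emph{capacity}. The cell \emph{covers} a pair $(u,v)\in C\times C$,
possibly with $u=v$, if one of $u,v$ lies in $S_C$ or both lie in $U_C$.
The total weight $\sum\wt u\wt v$ of the ordered pairs covered by $C$ is
\begin{equation}\label{eq:area}
\ar(C)=(2\sigma+\ups)\wt C-(\sigma^2+\sigma\ups+\tau\ups)\,.
\end{equation}
We call $C$ a \emph{clique} if $C=U_C$, and a \emph{star} with \emph{leaves}
$T_C$ if $U_C=\emptyset$.

A \emph{$t$-scheme} on $V$ is a family of cells of capacity at most $1$, each
having one of $t$ colors, such that cells of the same color are disjoint and
every pair in $V\times V$ is covered. In a $t$-scheme \emph{with hole
$Y\subseteq V$} the pairs in $Y\times Y$ need not be covered. Most of the
paper is devoted to the following result.

\begin{thm}\label{thm:scheme}
\begin{enumerate}
\item[(i)] For every $\eps>0$ and every large enough $t$ there is a
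$t$-scheme on a set of weight at least $t-7/8-\eps$.
\item[(ii)] There is an absolute constant $K_0$ such that, if $V$ has a
$t$-scheme with a hole of weight at most $4$, then $\wt V\le t-7/8+K_0/t$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take a $t$-scheme on a set of weight at least $t-7/8-\eps/2$. Replace each
element $u$ by $\lfloor(n-3)\wt u\rfloor$ vertices, and give each edge the
color of a cell which covers the corresponding pair. A monochromatic path
stays inside one cell, in which the vertices coming from $T$ are adjacent
only to those coming from $S$. Hence it has at most
$(n-3)(2\sigma+\ups)+1\le n-2$ vertices, and there is no monochromatic $P_n$
or $C_{\ev n}$. Now take $2^s$ copies of this graph indexed by $\{0,1\}^s$,
and join two copies in color $t+j$ if their indices first differ in the $j$th
coordinate. The last $s$ colors span bipartite graphs.
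\end{proof}

For the upper bound we need two results of Figaj and {\L}uczak. The first
one formalizes the connected matching method of~\cite{L}, and the second is a
consequence of Tutte's theorem.

\begin{lemma}[{\cite[Lemma~3]{FL}}]\label{l:FL}
Let $a_1,\dots,a_{t+s},c>0$. Suppose that for every $\delta>0$ there is
$\eps>0$ such that the following holds for large $n$. Whenever a graph with
$N>(1+\delta)cn$ vertices and at least $(1-\eps)\binom N2$ edges is colored
with $t+s$ colors, some component of some color $i$ contains a matching
saturating at least $a_in$ vertices, and is non-bipartite if $i>t$. Then
$$R(C_{\ev{a_1n}},\dots,C_{\ev{a_tn}},C_{\od{a_{t+1}n}},\dots,
C_{\od{a_{t+s}n}})\le(c+o(1))n\,.$$
\end{lemma}

\begin{lemma}[{\cite[Lemma~7]{FL}}]\label{l:tutte}
If no matching in a graph on $N$ vertices saturates $n$ or more vertices,
then the vertex set has a partition $S\cup T\cup U$ such that
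$2|S|+|U|<n+\sqrt N$, no edge joins $T$ to $U$, and $T$ induces a graph of
maximum degree less than $\sqrt N$.
\end{lemma}

In the next proof we get rid of missing edges by sorting vertices into
boundedly many types, an idea taken from Letzter~\cite{Let}. The labels
$0,1,*$ come from \cite{LSS,JS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $c=2^s(t-7/8+K/t)$ for a large absolute constant $K$. We verify the
assumption of Lemma~\ref{l:FL} with $a_i=1$ for $i\le t$ and
$a_{t+j}=\beta_j$. Fix $\delta>0$, and suppose that a colored graph violates
it, where $\eps$ is small and $n$ is large. By passing to a densest induced
subgraph we may assume that $N=\lceil(1+\delta)cn\rceil$.

Consider the vertex sets of all components of colors $i\le t$, and of the
non-bipartite components of colors $i>t$. As long as two sets of the same
color have at most $n/2$ vertices each, replace them by their union. This
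leaves at most $2N/n+1$ sets in each color. Partition each set into $S,T,U$,
putting all of it into $U$ if it has at most $n$ vertices and using
Lemma~\ref{l:tutte} otherwise. Delete the edges of its color inside $T$. In
total $O(n^{3/2})$ edges are deleted. For each $j\in[s]$, label the vertices
of the bipartite components of color $t+j$ by $0$ and $1$ according to a
bipartition, and label the other vertices by $*$.

The \emph{type} of a vertex records its $s$ labels and all the parts which
contain it. The number of types is at most some $L$ independent of $n$ and
$\eps$. Let $V$ be the set of types with at least $\delta cn/(2L)$ vertices.
As $\eps$ is small, any two types in $V$, equal or not, are joined by an
undeleted edge. Let the weight of a type be the number of its vertices
divided by $n+\sqrt N$. Then $\wt V>c$. Our sets become cells in $V$, of
capacity at most $1$ in colors $i\le t$ and at most $\sqrt t$ in the other
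colors. Every pair of types is either covered by a cell, or has $j$th labels
$0$ and $1$ for some $j$.

Let $\omega(u)$ be the number of labels $*$ of $u$. For $z\in\{0,1\}^s$ let
$V_z$ consist of the types whose $j$th label is $z_j$ or $*$ for every $j$.
Then $\wt V=\sum_z\int_{V_z}2^{-\omega}$, so we reach a contradiction once we
show that
\begin{equation}\label{eq:cube}
\int_{V_z}2^{-\omega}\le t-\tfrac78+O(1/t)
\end{equation}
with an absolute implied constant.

Let $W_j=\{u\in V_z:\omega(u)\le j\}$. All pairs in $W_j$ are covered by the
cells restricted to $W_j$, and $u$ lies in at most $\omega(u)$ cells of
colors greater than $t$. Thus, by~\eqref{eq:area},
\begin{equation}\label{eq:Wj}
\wt{W_j}^2\le t\wt{W_j}+\sqrt t\int_{W_j}\omega\,.
\end{equation}
In particular $\wt{W_j}\le t+j\sqrt t$. Put $j_0=\lfloor\sqrt t/4\rfloor$,
$W=W_{j_0}$ and $Y=W\setminus W_0$. The types outside $W$ contribute at most
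$\sum_{j>j_0}2^{-j}(t+j\sqrt t)=O(1/t)$ to~\eqref{eq:cube}, and those in $W$
at most $\wt W-\wt Y/2$. The first $t$ colors form a $t$-scheme on $W$ with
hole $Y$. So, if $\wt Y\le4$, then \eqref{eq:cube} follows from
Theorem~\ref{thm:scheme}(ii). If $\wt Y>4$, then \eqref{eq:Wj} gives
$\wt W\le t+\wt Y/4$, and hence $\wt W-\wt Y/2<t-1$.
\end{proof}

\section{Three auxiliary results}\label{sec:aux}

The first result is Kahn's extension~\cite{Kahn} of a theorem of Pippenger
and Spencer~\cite{PS}.

\begin{lemma}\label{l:kahn}
For all $k$ and $\eps>0$ there is $\delta>0$ such that the edges of any
$k$-uniform hypergraph with degrees at most $D$ and codegrees at most
$\delta D$ can be split into at most $(1+\eps)D$ matchings.
\end{lemma}

The second one provides a sparse family of centers with which many different
sets can be covered without waste.

\begin{lemma}\label{l:flex}
Fix positive integers $k$ and $M$, let $h$ be large, and let $h\le m\le2kh$.
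There are families $\Sa_1,\dots,\Sa_h$, each consisting of pairwise disjoint
subsets of $[m]$ of size at most $k$, such that $\sum_c|\Sa_c|=O(m^{3/2})$
and the following holds. Suppose that $\Omega\subseteq[m]$ differs in at most
$M$ elements from the set of odd or the set of even numbers in $[m]$, and
that $I\subseteq[h]$ satisfies $|I|\ge h-M$ and $k|I|\ge|\Omega|$. Then
$\Omega$ can be covered by choosing at most one set from each $\Sa_c$ with
$c\in I$.
\end{lemma}

\begin{proof}
Let $\Ka$ be the family of non-empty subsets of $[m]$ of size at most $k$ and
diameter at most $2(k+M)$. Then $|\Ka|=O(m)$, and each member of $\Ka$ meets
at most $\Delta=\Delta(k,M)$ members, itself included. For each $c\in[h]$
mark every member of $\Ka$ with probability $p=m^{-1/2}$, all choices being
independent. Let $\Sa_c$ consist of the sets marked for $c$ which meet no
other set marked for $c$. With probability at least $1/2$ we have
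$\sum_c|\Sa_c|=O(m^{3/2})$.

Fix $\Omega$ and $I$. Cut $\Omega$ into
$\ell=\lceil|\Omega|/k\rceil=\Theta(m)$ groups, each made of at most $k$
consecutive elements of $\Omega$. All the groups belong to $\Ka$. Fix $\ell$
indices in $I$, and join a group $S$ to an index $c$ if $S\in\Sa_c$. If this
bipartite graph has no perfect matching, then by Hall's theorem some $i$
groups and $j$ indices with $i+j=\ell+1$ span no edge. Among any $i$ groups
we can find at least $i/\Delta^2$ such that no member of $\Ka$ meets two of
them. The edges at these groups appear independently, each with probability
at least $p(1-p)^\Delta\ge p/2$. Summing over $a=\min\{i,j\}$, we see that
the probability of failure is at most
$$\sum_{a\ge1}2\ell^{2a}\exp\Big(-\frac{pa\ell}{4\Delta^2}\Big)\le
\exp(-m^{1/3})\,.$$
There are only $m^{O(1)}$ pairs $(\Omega,I)$, so the assertion follows.
\end{proof}

The last lemma counts positive eigenvalues, in the spirit of the
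Graham--Pollak theorem~\cite{GP}.

\begin{lemma}\label{l:trace}
Let $X$ be a weighted set, let $\rho$ be a positive function on $X$, and let
$E,E'$ be symmetric matrices indexed by $X$. Suppose that $E$ has
non-negative entries, $\int_XE(u,\cdot)\le\rho(u)$ for all $u$, the matrix
$E-E'$ is positive semidefinite, and the quadratic form of $E'$ is
non-positive on a subspace of codimension at most $d$. Then
$$\sum_{u\in X}\wt u\,\frac{E'(u,u)}{\rho(u)}\le d\,.$$
\end{lemma}

\begin{proof}
Multiply the $(u,v)$ entries of $E$ and $E'$ by
$\sqrt{\wt u\wt v/(\rho(u)\rho(v))}$, and call the resulting matrices
$\tilde E$ and $\tilde E'$. The matrix $\tilde E$ is similar to the
non-negative matrix with entries $E(u,v)\wt v/\rho(u)$, whose row sums are at
most $1$. Hence all eigenvalues of $\tilde E$, and so also of $\tilde E'$,
are at most $1$. Since at most $d$ eigenvalues of $\tilde E'$ are positive,
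its trace is at most $d$.
\end{proof}

\section{A first look at the construction}\label{sec:gadget}

We begin with an informal description. In the coloring of~\cite{SYXL}, each
color but one consists of two stars, with centers $A_l$ and $B_l$ of weight
$1/2$. These stars cover the pairs between different sets $A_l\cup B_l$
without waste. The pairs between $A_l$ and $B_l$ then take up one more color,
which accounts for the $-1$ in~\eqref{eq:old}.

We keep the two stars per color, but group the colors into gadgets of $r$.
Inside a gadget we cover the pairs with the help of extra stars, in such a way
that an element lies on average in only about $r+7/8$ stars. The drawback is
that many elements are left with colors of their own gadget which they do not
use. In Section~\ref{sec:lower} these colors are spent, almost without loss,
on covering pairs which involve an additional set of weight $O(\sqrt t)$.

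\begin{lemma}\label{l:gadget}
Let $r\ge10$ and $r\equiv2\pmod4$. There is a weighted set $\Gamma$, with
weights in $\{1/4,1/2\}$, partitioned into sets $A_1,B_1,\dots,A_r,B_r$ of
weight $1/2$, and a family of stars covering all pairs in $\Gamma$. The
family consists of $2r$ \emph{main} stars with centers $A_l,B_l$, and $r+1$
\emph{minor} stars with centers $D_0,\dots,D_r$ of weight $1/2$. Moreover:
\begin{enumerate}
\item[(a)] the stars centered at $A_l$ and $B_l$ are disjoint, and the weight
$\phi_l$ of the set $\Phi_l$ of elements lying in neither of them is a
positive multiple of $1/2$;
\item[(b)] $D_1\cup\dots\cup D_r=B_1\cup\dots\cup B_r$;
\item[(c)] the weights of the minor stars, leaves included, add up to
$\sum_l\phi_l+\frac78r+\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let each $A_l$ be a single element of weight $1/2$, and let
$x_1,\dots,x_{2r}$ be elements of weight $1/4$. Put
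\begin{gather*}
B_l=\{x_{2l-1},x_{2l}\}\quad(1\le l\le r),\qquad
D_l=\{x_{2l},x_{2l+1}\}\quad(1\le l<r),\\
D_r=\{x_{2r},x_1\},\qquad D_0=\{x_{2r-1},x_1\}.
\end{gather*}
Then (b) holds. Let $q=r/2-1$, which is even, and view $x_1,\dots,x_{2r-1}$
as a cycle of length $4q+3$. Its edges are exactly the centers
$B_1,\dots,B_{r-1}$ and $D_0,\dots,D_{r-1}$. We assign leaves as follows,
naming each star by its center.
\begin{itemize}
\item $A_l$ is a leaf of $A_{l+1},\dots,A_r$ and of $D_1,\dots,D_r$.
\item For $i<2r$, the element $x_i$ is a leaf of $\{x_{i+2j},x_{i+2j+1}\}$
for $j=1,\dots,q$, where the indices are taken modulo $2r-1$.
\item $x_{2r}$ is a leaf of $D_1,\dots,D_{r-1}$.
\end{itemize}
The first rule covers all pairs of distinct elements involving some $A_l$.
The second covers the pairs at distances $2,\dots,2q+1$ on the cycle. The
third covers $x_{2r}$ with $x_2,\dots,x_{2r-1}$. Every remaining pair lies
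inside a center.

The stars centered at $A_l$ and $B_l$ are clearly disjoint. The first has
weight $l/2$, while the second has weight $1/2+q/4$ for $l<r$ and $1/2$ for
$l=r$. This gives (a). The weights of all the stars add up to
$$\frac{3r+1}2+\frac{r(r-1)}4+\frac{r^2}2+\frac{(2r-1)q}4+\frac{r-1}4
=r^2+\frac78r+\frac12\,,$$
where the first term counts the centers and the others count the leaves. The
main stars contribute $r^2-\sum_l\phi_l$, so (c) follows.
\end{proof}

\section{Many colors: the lower bound}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}(i)]
Fix $r$ as in Lemma~\ref{l:gadget}. For every large $t$ we construct a
$t$-scheme on a set of weight $t-7/8-4/r$. This is enough, since $r$ can be
arbitrarily large. The set consists of $\nu$ copies of $\Gamma$, which we
call \emph{gadgets}, and a set $F$ of \emph{points}. Each gadget has $r$
\emph{main} colors of its own, and there are $h$ further \emph{auxiliary}
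colors. We shall have
\begin{equation}\label{eq:sizes}
t=r\nu+h\,,\qquad \wt F=h-\tfrac78-\tfrac4r\,,
\end{equation}
so the total weight is as claimed.

\step{Step 1. Parameters.}

Put $\eta=1/(4r^2)$, $\theta=1/8-1/r$, and $z_l=\phi_l(1/\eta-1)$. Each $z_l$
is a multiple of $1/2$ and is at least $2r+1$. For $u\in\Gamma$ let $d(u)$ be
the number of sets $\Phi_l$ containing $u$, and let $e(u)$ be the number of
minor stars containing $u$. Define
\begin{gather*}
Q(u)=r\ \text{ for }u\in A_l\,,\qquad Q(u)=z_l-r-1\ \text{ for }u\in B_l\,,\\
b(u)=2Q(u)+e(u)-2d(u)\,.
\end{gather*}
Since $Q(u)\ge r\ge d(u)$, the number $b(u)$ is a non-negative integer. By
Lemma~\ref{l:gadget}(c) and the identity $\int_\Gamma d=\sum_l\phi_l$,
\begin{equation}\label{eq:intb}
\int_\Gamma b=\sum_l(z_l-1)+\int_\Gamma e-2\sum_l\phi_l
=\sum_l(z_l-\phi_l)-\frac r8+\frac12\,.
\end{equation}
Choose $\eta'>0$ such that $\eta/\eta'$ is an integer and
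\begin{equation}\label{eq:eta}
d(u)\eta+b(u)\eta'\le1/r\quad\text{for all }u\in\Gamma\,.
\end{equation}
Split each element of $\Gamma$ into \emph{blocks} of weight $\eta$, and each
block into new elements of weight $\eta'$, which inherit the roles of the old
element in all the stars. From now on $\Gamma$ denotes this refined set.

Let $w$ be a large multiple of $1/\eta'$. We take $F=[m]$, where
$m=w(h-7/8-4/r)$, and give each point the weight $1/w$. Note that $1/8$,
$1/r$, $\eta$ and $\eta'$ are multiples of $1/w$.

\step{Step 2. Placements.}

A \emph{placement} of a gadget consists of the following pairwise disjoint
subsets of $F$:
\begin{itemize}
\item for each $l$ and each block contained in $\Phi_l$, a \emph{main line}
of weight $1-\eta$;
\item for each $u\in\Gamma$, exactly $b(u)$ \emph{auxiliary lines} of weight
$1-\eta'$;
\item a set $X_0$ of weight $\theta$.
\end{itemize}
In addition, it assigns pairwise distinct auxiliary colors to the minor stars
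and the auxiliary lines. A line is \emph{attached} to $u$ if it belongs to
$u$ or to the block containing $u$.

A \emph{slot} is a pair $(y,c)$, where $y$ is a point and $c$ is an auxiliary
color. The placement \emph{uses} this slot if $y$ lies in an auxiliary line
of color $c$, or if $y\in X_0$ and $c$ is the color of one of
$D_1,\dots,D_r$. It also uses every unordered pair of distinct points which
lie in a common line. Let $p$ and $p'$ be the numbers of pairs and of slots
used by a placement. As $w\to\infty$ we have $2p/w^2\to\sum_L\wt L^2$, where
the sum is over all lines, while $p'/w$ equals $r\theta$ plus the total
weight of the auxiliary lines. Hence $2p/w^2-p'/w$ tends to
$$\sum_l\frac{\phi_l}{\eta}(1-\eta)^2-(1-\eta')\int_\Gamma b-r\theta
\ \ge\ \sum_l(z_l-\phi_l)-\int_\Gamma b-r\theta\ =\ \frac12\,,$$
where we used~\eqref{eq:intb}. We can therefore fix $w$ so that
\begin{equation}\label{eq:slots}
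wp'\le2p\,.
\end{equation}
All the parameters chosen so far depend only on $r$. In the rest of the proof
$t\to\infty$, and the implied constants may depend on $r$.

\step{Step 3. Packing the placements.}

Let $h$ be the least positive integer with $h\equiv t\pmod r$ for which
$\nu=(t-h)/r$ is at most $(1-\frac1{4p})\binom m2/p$. Then \eqref{eq:sizes}
holds, $h$ and $m$ are of order $\sqrt t$, and
\begin{equation}\label{eq:nu}
\nu=\Big(1-\frac1{4p}-o(1)\Big)\binom m2\Big/p\,.
\end{equation}
Apply Lemma~\ref{l:flex} with $k=w/2$ and a large constant $M=M(r)$ to obtain
a family $\Sa_c$ for each auxiliary color $c$.

Let $\Ha$ be the $(p+p')$-uniform hypergraph whose vertices are the pairs of
points and the slots, and whose edges are the sets used by single placements.
It is invariant under permutations of the points and of the auxiliary colors.
So every pair has degree $D=|\Ha|p/\binom m2$, and every slot has degree
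$|\Ha|p'/(mh)$. The latter is at most $D$, by \eqref{eq:slots} and
$h\ge m/w$. Any two distinct vertices of $\Ha$ together involve at least
three points or colors, so their orbit has size of order at least $m^3$. Thus
all codegrees are $O(|\Ha|/m^3)=o(D)$. By Lemma~\ref{l:kahn}, there are
$(1-o(1))\binom m2/p$ placements, no two of which use the same pair or slot.

Discard the $O(m^{3/2})$ of them which use a slot $(y,c)$ with $y$ in a
member of $\Sa_c$. By~\eqref{eq:nu} at least $\nu$ placements remain, and we
give one to each gadget. These $\nu$ placements leave
$(\frac1{4p}+o(1))\binom m2\le\nu/2$ pairs of points unused. Each point
occurs in at most $m+h=o(\nu)$ of them. Hence we can greedily assign the
unused pairs to distinct gadgets, so that each pair is disjoint from the
placement of its gadget.

\step{Step 4. The cells.}

In each gadget, the stars centered at $A_l$ and $B_l$ get the $l$th main
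color of the gadget. Each block contained in $\Phi_l$ forms a clique of this
color together with the corresponding main line. If an unused pair was
assigned to the gadget, it forms a clique in the first main color. Each
auxiliary line forms a clique together with its element $u$. These cliques
and the minor stars get the colors given by the placement. We add the points
of $X_0$ as leaves to the stars centered at $D_1,\dots,D_r$. All the cliques
have weight at most $1$, and they cover all pairs in $F\times F$. The pairs
inside a gadget are covered by Lemma~\ref{l:gadget}.

Next, order the gadgets. Let $A,B$ be the two centers of a main color of one
gadget, and $A',B'$ those of a main color of a later gadget. As
in~\cite{SYXL}, we make the elements of $A$ leaves of $A'$, those of $B$
leaves of $B'$, those of $A'$ leaves of $B$, and those of $B'$ leaves of $A$.
This covers all pairs between different gadgets, and keeps the cells of each
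color disjoint.

\step{Step 5. The pairs between a gadget and $F$.}

Fix a gadget and $l\in[r]$. Let $Z$ be the set of points lying in cliques of
its $l$th main color. Then $\wt Z\le z_l+2/w\le z_l+1/r$. Choose a partition
$F\setminus Z=X_A\cup X_B$ such that
\begin{itemize}
\item $X_A$ contains $X_0$ and all lines attached to elements of $B_l$;
\item $X_B$ contains all lines attached to elements of $A_l$;
\item $\wt{F\setminus X_A}=h/2+r-1/r$;
\item $X_A$ differs from the set of odd points in $O(1)$ points.
\end{itemize}
This is possible: the sets named in the first two conditions contain $O(1)$
points, they are disjoint from each other and from $Z$, and the third
condition prescribes $|X_A|=m/2+O(1)$. Make the points of $X_A$ leaves of
$A_l$, and the points of $X_B$ leaves of $B_l$.

For $u\in A_l$ put $F(u)=F\setminus X_A$, and for $u\in B_l$ put
$F(u)=F\setminus(X_B\cup X_0)$. By Lemma~\ref{l:gadget}(b), all pairs $(u,y)$
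with $y\in F\setminus F(u)$ are now covered. We claim that
\begin{equation}\label{eq:Fu}
\wt{F(u)}\le h/2+Q(u)-1/r\,.
\end{equation}
For $u\in A_l$ this is the third condition above. For $u\in B_l$ we have,
by~\eqref{eq:sizes},
\begin{align*}
\wt{F(u)}&=\wt Z+\wt{X_A}-\theta\\
&\le\Big(z_l+\frac1r\Big)+\Big(\frac h2-\frac78-r-\frac3r\Big)
-\Big(\frac18-\frac1r\Big)=\frac h2+Q(u)-\frac1r\,.
\end{align*}

The lines attached to $u$ lie in $F(u)$, and their points are covered with
$u$ by cliques. By~\eqref{eq:eta}, these lines have total weight
$$d(u)(1-\eta)+b(u)(1-\eta')\ge d(u)+b(u)-1/r\,.$$
Let $\Omega(u)$ be the rest of $F(u)$. From~\eqref{eq:Fu} and the definition
of $b(u)$ we get
$$\wt{\Omega(u)}\le\frac h2+Q(u)-d(u)-b(u)=\frac{h-e(u)-b(u)}2\,.$$
The set $I(u)$ of auxiliary colors in which $u$ lies in no cell so far has
exactly $h-e(u)-b(u)$ elements, so $|\Omega(u)|\le k|I(u)|$. Moreover,
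$\Omega(u)$ differs from the set of even or the set of odd points in $O(1)$
points. These bounds do not depend on $M$, so we may assume that $M$ was
chosen large enough for Lemma~\ref{l:flex} to apply to $\Omega(u)$ and
$I(u)$.

Finally, make each member of $\Sa_c$ the center of a star of color $c$, and
make $u$ a leaf of the stars which the lemma selects for it. These centers
have weight at most $1/2$, and by Step~3 they avoid all other cells of their
color. Now every pair is covered and the cells of each color are disjoint, so
we have a $t$-scheme.
\end{proof}

\section{Many colors: the upper bound}\label{sec:upper}

Like Knierim and Su~\cite{KS}, we measure how far a scheme is from attaining
the trivial bound $\wt V\le t$, and distribute this loss among the elements.
The main new tool is Lemma~\ref{l:trace}, which we apply twice. All implied
constants in this section are absolute.

\begin{proof}[Proof of Theorem~\ref{thm:scheme}(ii)]
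Let $Y$ be the hole and let $N=\wt V$. We may assume that $N\ge t-1$. Replace
each cell of weight at most $1$ by the clique on the same set. Then merge
cliques until each color has at most one cell of weight at most $1/2$.

For a cell $C$ put $\lambda_C=\wt C-\ar(C)$ and $\xi=1-2\sigma-\ups\ge0$.
By~\eqref{eq:area},
$$\lambda_C=\xi\wt C+\sigma^2+\sigma\ups+\tau\ups\,.$$
If $\wt C>1$, then $\tau>\sigma$, and so
$\lambda_C\ge\xi+\sigma^2+2\sigma\ups=\sigma(2-3\sigma)+\xi(1-2\sigma)$.
The other cells have $\sigma=0$. Hence every cell satisfies
\begin{equation}\label{eq:lam}
\lambda_C\ge\sigma_C(2-3\sigma_C)\ge\sigma_C/2\,.
\end{equation}
It also follows that $1-\ups_C=\xi+2\sigma_C\le5\lambda_C$ whenever
$\wt C>1/2$.

Let $E(u,v)+1$ be the number of cells covering $(u,v)$. Then $E\ge0$ outside
$Y\times Y$. For $u\notin Y$ put $\rho(u)=\int_VE(u,\cdot)\ge0$. Since
$\sum_C\wt C\le tN$ and $\sum_C\ar(C)=N^2+E(V,V)$, we have
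\begin{equation}\label{eq:Lam}
\Lambda:=\sum_C\lambda_C+\int_{V\setminus Y}\rho\ \le\ N(t-N)+16\,.
\end{equation}
As $\Lambda\ge0$, this gives $N\le t+4$, so we may assume that $t$ is large.
Then \eqref{eq:Lam} gives $N\le t+1$ and $\Lambda=O(t)$, and it shows that it
is enough to prove
\begin{equation}\label{eq:goal}
\Lambda\ge\tfrac78t-O(1)\,.
\end{equation}

Define
$$\mu(u)=\frac2t\sum_{C:\,u\in S_C}\wt C\,,\qquad
g(u)=\max\{0,\,1-3/t-\mu(u)\}\,.$$
A cell $C$ covers $u$ with a set of weight at most $\wt C$, $1-\sigma_C$ or
$\sigma_C$, according as $u$ lies in $S_C$, $U_C$ or $T_C$. So, if
$u\notin Y$ lies in exactly $j$ of the sets $U_C$, then
$t-1\le t\mu(u)/2+j+(t-j)/2$. Since $E(u,u)\ge\max\{0,j-1\}$, we get
\begin{equation}\label{eq:diag}
E(u,u)\ge tg(u)\quad\text{for }u\notin Y\,.
\end{equation}
Moreover, $\ups_C\le(1-2\sigma_C)\wt C$ for every cell, and thus
\begin{equation}\label{eq:ups}
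\sum_C\ups_C\le t\int_V(1-\mu)\le t\int_{V\setminus Y}g+O(t)\,.
\end{equation}
The number of cells is at most $\sum_C(\ups_C+5\lambda_C)+t$, so it too is
at most $t\int_{V\setminus Y}g+O(t)$.

Call a cell \emph{strong} if $\sigma_C\ge1/12$. By~\eqref{eq:lam} there are
$O(t)$ strong cells. Let $V_*$ be the set of elements outside $Y$ which lie
in the center of a cell that is not strong, and let
$V'=V\setminus(Y\cup V_*)$. Split $V'$ into sets $V_0$, $V_1$, $V_2$ of
elements lying in no center, in exactly one center, and in at least two
centers, respectively.

Write $E=E_U+E_S$, where $E_U(u,v)$ is the number of cells with
$u,v\in U_C$. The matrix $E_U$ is positive semidefinite. The quadratic form
of $E_S$, evaluated at the vector with entries $\wt uf(u)$, equals
$$\sum_C\Big(2\int_{S_C}f\int_Cf-\Big(\int_{S_C}f\Big)^2\Big)
-\Big(\int_Vf\Big)^2 .$$
It is non-positive if $f$ has zero integral over every center. If $f$ also
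has zero integral over every $U_C$, then the form of $E$ is non-positive as
well. Note that only the centers of strong cells meet $V'$.

We first apply Lemma~\ref{l:trace} with $E'=E$ and $X=\{u\in V':g(u)>0\}$,
on which $\rho>0$ by~\eqref{eq:diag}. For $d$ we take the number of cells
plus the number of strong cells. Using~\eqref{eq:diag} we obtain
$$\int_X\frac g\rho\le\int_Xg+\wt{V_*}+O(1)\,.$$
Since $\rho\ge\frac43-\frac4{9\rho}$, it follows that
$\int_{V'}g\rho\ge\frac89\int_{V'}g-\frac49\wt{V_*}-O(1)$. By~\eqref{eq:lam},
the cells which are not strong contribute at least $\frac74\wt{V_*}$ to
$\sum_C\lambda_C$. As $\frac74-\frac49>\frac54$, we arrive at
\begin{equation}\label{eq:master}
\Lambda\ge\frac54\wt{V_*}+\sum_{C\text{ strong}}\lambda_C
+\int_{V'}\Big((1-g)\rho+\frac89g\Big)-O(1)\,.
\end{equation}
We now distinguish two cases.

\step{Case 1. $\wt{V_0}\ge63$.}

Let $u\in V_0$. Each cell $C$ containing $u$ covers it with a set of weight
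at most $1-\sigma_C$, so
$$\rho(u)+\sum_{C\ni u}\sigma_C\le t-N\le1\,.$$
If $E_U(u,v)=0$, then $v$ lies in the center of a cell containing $u$. Hence
$E_U(V_0,V)\ge\wt{V_0}(N-1)$. On $V_0\times V_0$ we have $E_U=E+1$, so
$E_U(V_0,V_0)\le\wt{V_0}^2+\wt{V_0}$. By the Cauchy--Schwarz inequality,
$$\sum_C\ups_C\ge\sum_C\ups_C^2=E_U(V,V)\ge
\frac{E_U(V_0,V)^2}{E_U(V_0,V_0)}\ge\frac{63}{64}(t-2)^2\,.$$
Thus \eqref{eq:ups} gives $\int_{V\setminus Y}g\ge\frac{63}{64}t-O(1)$.
By~\eqref{eq:master} we have $\Lambda\ge\frac89\int_{V\setminus Y}g-O(1)$,
and \eqref{eq:goal} follows.

\step{Case 2. $\wt{V_0}<63$.}

From now on $C$ and $C'$ denote strong cells. Put
$$A_C=S_C\cap V_1\,,\quad a_C=\wt{A_C}\,,\quad b_C=\sigma_C-a_C\,,\quad
\kappa_C=\int_{A_C}\rho\,.$$
On $A_C$ the function $g$ has the constant value
$g_C=\max\{0,1-3/t-2\wt C/t\}$.

Let $X$ be obtained from $V_2$ by removing the centers of all $C$ with
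$b_C<1/8$. For $u\in X$ we have $E_S(u,u)\ge1$, and in particular
$\rho(u)>0$. Lemma~\ref{l:trace} with $E'=E_S$ shows that $\int_X1/\rho$ is
at most the number of $C$ with $b_C\ge1/8$. Both $\rho$ and $\frac89$ are at
least $\frac12-\frac1{16\rho}$, and $\wt{V_2\setminus X}$ is at most the sum
of those $b_C$ which are less than $1/8$. Therefore
$$\int_{V_2}\Big((1-g)\rho+\frac89g\Big)\ge
\frac12\wt{V_2}-\sum_C\min\Big\{\frac{b_C}2,\frac1{16}\Big\}\,.$$
Let
$$\psi_C=\lambda_C-\frac38b_C-\min\Big\{\frac{b_C}2,\frac1{16}\Big\}\,.$$
Since $\sum_Cb_C\ge2\wt{V_2}$, inequality~\eqref{eq:master} yields
$$\Lambda\ge\frac54\wt{V_*\cup V_2}+\sum_C\Big(g_C\big(\psi_C+\tfrac89a_C\big)
+(1-g_C)(\psi_C+\kappa_C)\Big)-O(1)\,.$$
For $1/12\le\sigma\le1/2$ we have
$\sigma(2-3\sigma)\ge\frac38\sigma+\frac1{16}$. Hence $\psi_C\ge\frac38a_C$,
and so $\psi_C+\frac89a_C\ge\frac54a_C$. Setting
$\delta_C=\max\{0,\frac54a_C-\psi_C-\kappa_C\}$ and recalling that
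$\wt{Y\cup V_0}=O(1)$, we get
\begin{equation}\label{eq:final}
\Lambda\ge\frac54N-\sum_C(1-g_C)\delta_C-O(1)\,.
\end{equation}

We claim that $\delta_C\le3/8$ for every $C$, and that
\begin{equation}\label{eq:two}
\delta_C+\delta_{C'}\le3/8\quad\text{for distinct $C,C'$ of the same color.}
\end{equation}
If $\sigma_C\le1/4$, then $\lambda_C\ge\frac54\sigma_C$ by~\eqref{eq:lam},
and $\delta_C=0$. Otherwise $\lambda_C\ge1/4$, and from $b_C\le1/2-a_C$ we get
$$\frac54a_C-\psi_C\le\chi(a_C)\,,\quad\text{where}\quad
\chi(a)=\min\Big\{\frac78a,\ \frac38a+\frac3{16}\Big\}\,.$$
As $a_C\le1/2$, this proves that $\delta_C\le3/8$.

To show~\eqref{eq:two} we may assume that both terms are positive. Let
$u\in A_C$ and $v\in A_{C'}$. The only center containing $u$ is $S_C$, the
only one containing $v$ is $S_{C'}$, and $C\cap C'=\emptyset$. So the cell
which covers $(u,v)$ has both elements in its part $U$. Hence
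$E_U(A_C,A_{C'})\ge a_Ca_{C'}$. On $A_C\times A_C$ we have $E_S=0$, so
$\kappa_C\ge E_U(A_C,A_C)$, and likewise for $C'$. Since $E_U$ is positive
semidefinite, $\kappa_C+\kappa_{C'}\ge2a_Ca_{C'}$, and therefore
$$\delta_C+\delta_{C'}\le\chi(a_C)+\chi(a_{C'})-2a_Ca_{C'}\,.$$
The right-hand side is affine in each variable on each of the intervals
$[0,3/8]$ and $[3/8,1/2]$. So it attains its maximum when both variables lie
in $\{0,3/8,1/2\}$, where $\chi$ takes the values $0$, $21/64$, $3/8$. A
direct check shows that this maximum is $3/8$, which proves~\eqref{eq:two}.

Finally, $1-g_C\le y_C+3/t$, where $y_C=\min\{1,2\wt C/t\}$. For the cells of
one color we have $\sum y_C\le2N/t\le2+2/t$. So the sum of $y_C\delta_C$ over
these cells exceeds the sum of their two largest values $\delta_C$ by
$O(1/t)$ at most, and by the claim it is at most $3/8+O(1/t)$. As there are
$O(t)$ strong cells, $\sum_C(1-g_C)\delta_C\le\frac38t+O(1)$. Now
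\eqref{eq:final} gives
$$\Lambda\ge\tfrac54t-\tfrac38t-O(1)=\tfrac78t-O(1)\,.$$
This establishes~\eqref{eq:goal}, and with it Theorems~\ref{thm:scheme}
and~\ref{thm:main}.
\end{proof}

\end{document}
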